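\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}
\newcommand{\EE}{\mathbb E}\newcommand{\FF}{\mathbb F}\newcommand{\CC}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rank}}\newcommand{\B}{\operatorname{B}}
\newcommand{\rL}{\mathrm L}\newcommand{\op}{\mathrm{op}}
\newcommand{\vnt}{\mathbin{\overline\otimes}}

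\begin{document}

\begin{center}
{\LARGE\bf Indices of property (T) subfactors\\[1mm] and the Connes embedding problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that if an extremal inclusion of property (T) II$_1$ factors has a Connes embeddable symmetric enveloping algebra, then its index is a limit of squared norms of finite graphs. This is the restriction that Popa conjectures for irreducible hyperfinite subfactors. For every $\lambda>4$ we construct an irreducible property (T) subfactor of index $\lambda$. Each $\lambda\in(4,4.026)$ thus gives a II$_1$ factor that fails to embed into $R^\omega$ because of a Jones index. The main tool is that the commutant of a property (T) factor in a matrix ultraproduct is an ultraproduct of finite dimensional algebras.
\end{abstract}

\section{Introduction}

A finite index subfactor is a generalized symmetry of a II$_1$ factor $M$, and the index is its first numerical invariant. Jones \cite{Jo83} determined its possible values. He also asked for the set $\cC(M)$ of indices of \emph{irreducible} subfactors of a given factor, above all for the hyperfinite factor $R$.

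Deformation/rigidity theory has produced factors for which $\cC(M)$ is known. In \cite{Va09,DV10} it consists of integers. Falgui\`eres and Raum \cite{FR11} realized every finite tensor C$^*$-category as a bimodule category and obtained finite sets $\cC(M)$ containing irrational numbers. For factors with property (T), the set of indices is countable \cite{Po86}. It is the set of positive integers for certain group factors \cite{CL25}, and property (T) factors with non-trivial fundamental group were found only recently \cite{Su26}.

All the irreducible indices computed in \cite{Va09,DV10,FR11} belong to
\[\EE^2=\overline{\{\|\Gamma\|^2 \mid \Gamma\text{ is a finite bipartite graph}\}}\,.\]
This set meets $(4,2+\sqrt5)$ in a countable set, whose least element is $\|E_{10}\|^2=4.0264\ldots$ (see \cite[Appendix I]{GHJ89}). Irreducible subfactors exist at every index above $4$ by \cite{Po93}. Popa conjectures, however, that $\cC(R)\subset\EE^2$, and he proved that weakly amenable subfactors have index in $\EE^2$ \cite{Po23}. Behind the conjecture is the expectation that approximation by matrices forces integrality. In this article we prove that it does so in the presence of property (T). We write $M\boxtimes_{e_N}M^\op$ for the symmetric enveloping algebra of \cite{Po99}.

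\begin{thmstar}\label{thm:A}
Let $N\subset M$ be an extremal finite index inclusion of II$_1$ factors with property (T). If $M\boxtimes_{e_N}M^\op$ embeds into $R^\omega$, then $[M:N]\in\EE^2$.
\end{thmstar}

Property (T) alone puts no restriction on the index. So the gap in the set of graph norms becomes an obstruction to Connes embeddability.

\begin{thmstar}\label{thm:B}
For every $\lambda>4$ there is an irreducible inclusion $N\subset M$ of II$_1$ factors with property (T) and index $\lambda$. If $\lambda\notin\EE^2$, for instance if $4<\lambda<4.026$, then the II$_1$ factor $M\boxtimes_{e_N}M^\op$ does not embed into $R^\omega$.
\end{thmstar}

The Connes embedding problem was answered negatively in \cite{JNVWY}, by complexity theory. Our proof does not use that result.

We do not settle Popa's conjecture for $R$ itself. We obtain the following case of it.

\begin{thmstar}\label{thm:C}
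Let $N\subset M$ be an irreducible finite index inclusion of hyperfinite II$_1$ factors. Assume that some extremal inclusion of property (T) II$_1$ factors forms a non-degenerate commuting square with $N^\omega\subset M^\omega$. Then $[M:N]\in\EE^2$.
\end{thmstar}

The proof of Theorems \ref{thm:A} and \ref{thm:C} has two steps. Let $M\subset M_1$ be the basic construction, placed inside a matrix ultraproduct.
\begin{enumerate}
\item We show that the commutants of $M_1$ and $M$ come from a sequence of inclusions of finite dimensional algebras. This produces integer matrices.
\item We average the Jones projection over the commutant of $M$. The result shows that, after deleting entries of small total weight, the squared norms of these matrices tend to $[M:N]$.
\end{enumerate}
The first step rests on the following general theorem. The word \emph{internal} is defined in Section \ref{sec:ultra}.

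\begin{thmstar}\label{thm:D}
Let $M$ be a property (T) II$_1$ factor contained in a tracial ultraproduct $\cM$ of matrix algebras. Then $M'\cap\cM$ is internal, that is, an ultraproduct of finite dimensional subalgebras.
\end{thmstar}

Theorem \ref{thm:D} is a unitary counterpart of the results of Kun \cite{Ku16} and Kun and Thom \cite{KT19} on sofic approximations of Kazhdan groups. The idea of selecting smallest almost invariant pieces and improving them by property (T) is Kun's. We recall that the version of Theorem \ref{thm:D} for Kazhdan groups was asked for by Alekseev and Thom, following the construction of a non-sofic group in 2026, and that a solution may have been announced together with the existence of non-hyperlinear groups. We have not been able to consult these works. We therefore give a full proof, and claim priority neither for that statement nor for disproving Connes embeddability without complexity theory. To our knowledge, the index obstruction is new.

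The subfactors in Theorem \ref{thm:B} come from a von Neumann algebraic form of the Rips construction of Ollivier and Wise \cite{OW07}, applied to the free probability models of \cite{GJS11,BHP12}. Generating a prescribed algebra by a representation of a Kazhdan group is an idea of \cite{CDI23}.

\section{Preliminaries and notations}

\subsection{Matrix ultraproducts}\label{sec:ultra}

Fix a free ultrafilter $\omega$. Let $H_n$ be finite dimensional Hilbert spaces and $\cM=\prod_\omega\B(H_n)$ the tracial ultraproduct. We usually drop the index $n$, and all limits are taken along $\omega$. We write $\tau=\Tr/\dim H$ and $\|x\|_2^2=\Tr(x^*x)/\dim H$, also for operators between other spaces. A separable algebra embeds into $R^\omega$ if and only if it embeds into such an $\cM$.

Enlarging $H_n$ by $o(\dim H_n)$ dimensions does not change $\cM$. A subalgebra of $\cM$ is \emph{internal} if, after such an enlargement, it equals $\prod_\omega A_n$ for some $*$-subalgebras $A_n\subset\B(H_n)$. Projections and partial isometries can be lifted. Hence a corner of an internal algebra is internal, and so is its transport by a partial isometry to another matrix ultraproduct.

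An asymptotic relation that holds for all bounded sequences holds uniformly on unit balls, because one can choose a worst element for each $n$. We use this without further comment.

\subsection{Property (T)}

Let $M$ be a II$_1$ factor with property (T). By \cite[Proposition 1]{CJ85}, there are a finite set $F\subset\cU(M)$ containing $1$ and a constant $\kappa$ such that
\begin{equation}\label{eq:T}
\|\xi-P\xi\|^2\le\kappa^2\sum_{u\in F}\|u\xi-\xi u\|^2
\end{equation}
for every vector $\xi$ of every $M$-$M$-bimodule. Here $P$ is the projection onto the central vectors. Applying \eqref{eq:T} to the Jones projection of $F''\subset M$ shows that $F$ generates $M$. Property (T) passes to amplifications and to finite index extensions \cite{Po86}. A II$_1$ factor generated by a unitary representation of a Kazhdan group has property (T), as one sees from the adjoint representations of the group on bimodules.

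\subsection{Three inequalities}

For a positive matrix $b$, put $q_s(b)=1_{(s,\infty)}(b^2)$, so that $b^2=\int_0^\infty q_s(b)\,ds$. For arbitrary $x,y$ and positive $b,c$ we have
\begin{align}
\||x|-|y|\|_2&\le\sqrt2\,\|x-y\|_2\,,\label{eq:AY}\\
\|b-c\|_2^2&\le\|b^2-c^2\|_1\,,\label{eq:PS}\\
\int_0^\infty\|q_s(b)-q_s(c)\|_2^2\,ds&\le\|b-c\|_2\,\|b+c\|_2\,.\label{eq:Co}
\end{align}
The first is from \cite{AY81} and the second is the Powers--St{\o}rmer inequality. For the third, see \cite[Section 1.2]{Co76}.

\subsection{The symmetric enveloping algebra}

Let $N\subset M$ have index $\lambda<\infty$, with basic construction $M_1=\langle M,e\rangle$. The inclusion is \emph{extremal} if $E_{M'\cap M_1}(e)=\lambda^{-1}$. Irreducible inclusions are extremal \cite{PP86}. For an extremal inclusion, $M\boxtimes_{e_N}M^\op$ is a II$_1$ factor generated by commuting copies of $M$ and $M^\op$ and a projection $e$, such that $\langle M,e\rangle$ and $\langle M^\op,e\rangle$ are the basic constructions of $N\subset M$ and $N^\op\subset M^\op$ \cite{Po99}.

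For a subalgebra $L$ of a tracial von Neumann algebra, $E_{L'}(x)$ is the element of least $2$-norm in the closed convex hull of $\{uxu^*\mid u\in\cU(L)\}$. It does not depend on the ambient algebra. In particular, $E_{(M^\op)'}(e)=\lambda^{-1}$.

\section{Proof of Theorem \ref{thm:D}}

Fix $F$ and $\kappa$ as in \eqref{eq:T}. Lift each $u\in F$ to unitaries on the spaces $H_n$, still denoted by $u$, with $1$ lifted to $1$. Define the \emph{energy} of a matrix by
\[\cE(x)=\sum_{u\in F}\|ux-xu\|_2^2\,.\]

\noindent{\bf Outline of the proof.} In Section \ref{sec:fam} we show that property (T) makes small energy uniformly small. In Section \ref{sec:blocks} we cover most of $H$ by almost invariant subspaces that cannot be divided further. In Section \ref{sec:group} we sort such subspaces into isomorphism classes, which identifies the commutant. We conclude in Section \ref{sec:end}.

\subsection{Central families}\label{sec:fam}

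A \emph{family} $x=(x_i)$ consists of a finite list of elements of $\B(H_n)$ for every $n$. Put $\|x\|_2^2=\sum_i\|x_i\|_2^2$ and $\cE(x)=\sum_i\cE(x_i)$. We call $x$ \emph{bounded} if $\sum_ix_i^*x_i$ and $\sum_ix_ix_i^*$ are bounded in operator norm, uniformly in $n$. We call $x$ \emph{central} if moreover $\cE(x)\to0$. For a family $b$ of positive matrices, \eqref{eq:Co} gives
\begin{equation}\label{eq:coarea}
\sum_i\int_0^\infty\cE(q_s(b_i))\,ds\le2|F|^{1/2}\,\|b\|_2\,\cE(b)^{1/2}\,.
\end{equation}

\begin{lemma}\label{lem:smooth}
There are unital completely positive maps $\Psi_n$ on $\B(H_n)$ and numbers $\gamma_n\to0$ with the following properties. Every family satisfies $\cE(\Psi x)\le\gamma_n\|x\|_2^2$. Every central family satisfies $\|\Psi x-x\|_2\to0$.
\end{lemma}

\begin{proof}
Put $\Phi=\frac1{4|F|}\sum_{u\in F}(2+\Ad u+\Ad u^*)$. This map is unital and completely positive, so it preserves the bounds of a family. On $\rL^2$ we have $0\le\Phi\le1$ and $\cE(x)=4|F|\langle(1-\Phi)x,x\rangle$.

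Bounded families are left and right bounded vectors in the Hilbert space ultraproduct of the spaces $\rL^2(\B(H_n))\otimes\ell^2$. So they span a normal $M$-$M$-bimodule. By \eqref{eq:T}, the spectrum of $\Phi$ on this bimodule lies in $[0,c]\cup\{1\}$ for some $c<1$. For fixed $k\le l$ it follows that $\lim\sup_x\|\Phi^kx-\Phi^lx\|_2\le c^k$, the supremum being taken over all families with bound $1$. Choose $l_n\to\infty$ so slowly that
\[\sup_x\|\Phi^kx-\Phi^{l_n}x\|_2\le c^k+1/l_n\qquad\text{for all }k\le l_n\,.\]
Put $\Psi=\Phi^{l_n}$. Since $(1-t)t^{2l}\le1/l$ on $[0,1]$, the first property holds with $\gamma_n=4|F|/l_n$. If $x$ is central, then $\|\Phi^kx-x\|_2\to0$ for every fixed $k$. This gives the second property.
\end{proof}

The next lemma orthogonalizes arbitrarily many projections, with a loss of energy that does not depend on their number.

\begin{lemma}\label{lem:flag}
Let $p_1,\dots,p_m$ be projections on $H$ and $t>0$. Put $R_j=(1+t\sum_{i<j}p_i)^{-1}$ and $a_j=(R_j-R_{j+1})^{1/2}$. Then $\sum_j\cE(a_j)\le8t\sum_j\cE(p_j)$.
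\end{lemma}

\begin{proof}
Define $T:H^m\to H\oplus H^m$ by $T\xi=(\sqrt t\sum_jp_j\xi_j,\ \xi)$. Since $\|T\xi\|\ge\|\xi\|$, there is a contractive left inverse $T^+$. Let $P_j$ be the projection onto $T(H^j)$, where $H^j$ consists of the first $j$ coordinates. Put $\Pi_j=P_j-P_{j-1}$ and $\Pi_{m+1}=1-P_m$. Let $\iota:H\to H\oplus H^m$ be the inclusion. The formula for the projection onto a graph gives $\iota^*P_j\iota=1-R_{j+1}$. Hence $a_j=|\Pi_j\iota|$.

Let $u\in F$ act diagonally and put $Y=uT-Tu$. Then $\|Y\|_2^2=t\sum_j\|[u,p_j]\|_2^2$. As $u$ preserves $H^j$, we have $(1-P_j)uP_j=(1-P_j)YT^+P_j$. Therefore
\[\sum_{i>j}\|\Pi_iu\Pi_j\|_2^2=\sum_{i>j}\|\Pi_iYT^+\Pi_j\|_2^2\le\|Y\|_2^2\,.\]
The same holds for $u^*$. So $\sum_j\|[u,\Pi_j]\|_2^2\le4\|Y\|_2^2$, and \eqref{eq:AY} finishes the proof.
\end{proof}

\subsection{Irreducible blocks}\label{sec:blocks}

We call a central family of projections $(e_j)$ \emph{irreducible} if it has the following property.
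\begin{itemize}
\item[(I)] If $(b_{jl})$ is a central family of positive matrices with $\sum_lb_{jl}^2\le e_j$ for all $j$, then there are scalars $\sigma_{jl}\ge0$ such that $\sum_{j,l}\|b_{jl}-\sigma_{jl}e_j\|_2^2\to0$.
\end{itemize}

\begin{proposition}\label{prop:blocks}
Let $0<\eta<1/4$. There are an irreducible family $(e_j)$ and a central family $(a_j)$ of positive matrices such that $\sum_ja_j^2\le1$ and $\sum_j\|e_ja_j\|_2^2\ge1-3\eta$.
\end{proposition}

\begin{proof}
For $\theta>0$, let $C_\theta$ be the largest $C$ with $\eta C\log2\le\log(1+C/\theta)$. Then $\theta C_\theta\to0$ as $\theta\to0$. Fix $\theta\le\eta$ with $4\theta C_\theta\le\eta$. Put $t=1/\theta$ and $\varepsilon_n=\gamma_n^{1/4}$.

\textit{Step 1. Selection.} Suppose that $p_1,\dots,p_{j-1}$ have been chosen, and define $R_j$ as in Lemma \ref{lem:flag}. Call a non-zero projection $p$ \emph{admissible at time $j$} if
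\begin{itemize}
\item $\cE(p)\le\varepsilon_n\tau(p)$, and
\item at least $\eta\rk p$ eigenvalues of $pR_jp$ are at least $\theta$.
\end{itemize}
Let $p_j$ be an admissible projection of minimal rank. Stop if there is none.

We have $\det R_{j+1}^{-1}=\det R_j^{-1}\cdot\det(1+tp_jR_jp_j)\ge\det R_j^{-1}\cdot2^{\eta\rk p_j}$. By concavity of the logarithm, every partial sum $C=\sum_j\tau(p_j)$ satisfies $\eta C\log2\le\log(1+tC)$. So the selection stops after some number $m$ of steps, and $\sum_j\tau(p_j)\le C_\theta$. The projection $1$ is not admissible at time $m+1$. Hence $\tau(R_{m+1})\le\eta+\theta\le2\eta$.

\textit{Step 2. The families.} Let $a_j$ be as in Lemma \ref{lem:flag}. Then $\sum_ja_j^2=1-R_{m+1}$ and $\cE(a)\le8tC_\theta\varepsilon_n\to0$. By \eqref{eq:coarea}, we can choose $s\in[2\theta,4\theta]$, depending on $n$, such that the projections $e_j=q_s(a_j)$ satisfy $\sum_j\cE(e_j)\to0$. We have
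\begin{equation}\label{eq:ej}
2\theta e_j\le a_j^2\le R_j\,,\qquad\rk e_j\le\rk a_j\le\rk p_j\,.
\end{equation}
In particular $\sum_je_j\le1/(2\theta)$, so $(e_j)$ is central. Moreover $\sum_j\tau(a_j^2(1-e_j))\le4\theta C_\theta\le\eta$. This gives the lower bound $1-3\eta$.

\textit{Step 3. Irreducibility.} Let $(b_{jl})$ be as in (I). Put $b'=\Psi b$ and $q_{jls}=q_s(b'_{jl})$. Give the triples $(j,l,s)$ the measure $\tau(q_{jls})\,ds$. Its total mass is $\|b'\|_2^2$, which is bounded. Fix $0<\beta<1/4$. Call a triple \emph{good} if $q=q_{jls}$ is non-zero and
\[\cE(q)\le\varepsilon_n\tau(q)\,,\qquad\tau(qe_j)\ge(1-\beta)\tau(q)\,.\]
By \eqref{eq:coarea} and Lemma \ref{lem:smooth}, the first condition fails on a set of mass $O(\gamma_n^{1/2}/\varepsilon_n)\to0$. The second fails on a set of mass at most
\[\beta^{-1}\sum_{j,l}\|(1-e_j)b'_{jl}\|_2^2\le\beta^{-1}\|b'-b\|_2^2\to0\,.\]

Take a good triple. At least half of the eigenvalues of $qe_jq$ on $qH$ are at least $1/2$. By \eqref{eq:ej}, $q$ is admissible at time $j$. Minimality gives $\rk q\ge\rk p_j\ge\rk e_j$. Hence $\|q-e_j\|_2^2\le2\beta\tau(q)$. Since $q-e_j$ has rank at most $2\rk q$, we get $\|q-e_j\|_1\le2\sqrt\beta\,\tau(q)$.

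Let $\sigma_{jl}^2$ be the Lebesgue measure of the set of $s$ for which $(j,l,s)$ is good. Integrating over $s$ and using \eqref{eq:PS}, we find
\[\sum_{j,l}\|b'_{jl}-\sigma_{jl}e_j\|_2^2\le\sum_{j,l}\|(b'_{jl})^2-\sigma_{jl}^2e_j\|_1\le2\sqrt\beta\,\|b'\|_2^2+o(1)\,.\]
As $\beta$ is arbitrary and $\|b'-b\|_2\to0$, property (I) follows.
\end{proof}

\subsection{Sorting the blocks}\label{sec:group}

\begin{proposition}\label{prop:sort}
Assume that $(e_j)$ is an irreducible family of non-zero projections with sum $1$, and that the lifts of $F$ commute with every $e_j$. Then $A=M'\cap\cM$ is internal.
\end{proposition}

\begin{proof}
Write $u_j=ue_j$, $d_j=\rk e_j$ and $x_{ij}=e_ixe_j$. The \emph{mass} of a set $J$ of indices is $\sum_{j\in J}\tau(e_j)$. Define
\[D(i,j)^2=\min_{U\in\cU(H)}\sum_{u\in F}\Tr|Uu_jU^*-u_i|^2\,,\qquad\varrho(i,j)=\frac{D(i,j)}{\min(d_i,d_j)^{1/2}}\,.\]
Then $D$ is a pseudometric. Since $1\in F$, we have $|d_i-d_j|\le D(i,j)^2$. It follows that
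\begin{equation}\label{eq:tri}
\varrho(i,k)\le\sqrt2\,(\varrho(i,j)+\varrho(j,k))\qquad\text{if }\varrho(i,j),\varrho(j,k)\le1\,.
\end{equation}
If $U$ attains the minimum, put $W_{ij}=e_iUe_j$. Then
\begin{equation}\label{eq:W}
\sum_{u\in F}\Tr|[u,W_{ij}]|^2\le D(i,j)^2\,,\qquad d_i+d_j-2\Tr|W_{ij}|^2\le D(i,j)^2\,.
\end{equation}

\textit{Step 1. For all $x\in A$ and $r>0$, we have $\sum_{\varrho(i,j)>r}\|x_{ij}\|_2^2\to0$.}

We may assume $\|x\|\le1$. We have $\sum_{i,j}\cE(x_{ij})=\cE(x)\to0$. By \eqref{eq:AY}, property (I) applies to the families $(|x_{ij}|)$ and $(|x_{ij}^*|)$. Fix a small $\beta>0$. Discard a set of pairs on which $\sum\|x_{ij}\|_2^2\to0$. For every remaining pair, $x_{ij}\neq0$ and there are scalars $\sigma,\sigma'$ with
\[\cE(x_{ij})+\||x_{ij}|-\sigma e_j\|_2^2+\||x_{ij}^*|-\sigma'e_i\|_2^2\le\beta\|x_{ij}\|_2^2\,.\]
Let $v$ be the partial isometry in the polar decomposition of $x_{ij}$. Then $\|x_{ij}-\sigma v\|_2^2\le\beta\|x_{ij}\|_2^2$. The rank of $v$ is at least $(1-O(\beta))\max(d_i,d_j)$, and $\cE(v)=O(\beta)\tau(e_j)$. Extending $v$ to a unitary gives $\varrho(i,j)=O(\sqrt\beta)$. For small $\beta$ this is at most $r$.

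\textit{Step 2. Clusters.} Fix $0<r<1/100$ with $13\kappa r<1$. We partition the indices as follows. Among the indices not yet used, choose $o$ such that the set $C^\circ$ of unused indices $j$ with $\varrho(o,j)\le r$ has maximal mass. Let the next cluster $C$ consist of the unused $j$ with $\varrho(o,j)\le3r$. By \eqref{eq:tri}, $\varrho\le9r$ on each cluster.

We claim that for every $r'>0$,
\begin{equation}\label{eq:tight}
\sum_C\frac1{|C|}\sum_{i,j\in C,\ \varrho(i,j)>r'}\tau(e_j)\to0\,.
\end{equation}
Otherwise, averaging over permutations of the clusters' elements gives a permutation $\pi$, preserving each cluster, for which the mass of $J=\{j\mid\varrho(\pi j,j)>r'\}$ does not tend to $0$. Put $x=\sum_{j\in J}W_{\pi j,j}$. This is a contraction. By \eqref{eq:W}, it defines a non-zero element of $\cM$ and $\cE(x)\le162r^2\|x\|_2^2$. Now \eqref{eq:T} gives $\|x-E_A(x)\|_2<\|x\|_2$, so $\langle E_A(x),x\rangle\ne0$. But $x$ is supported on pairs with $\varrho>r'$. This contradicts Step 1 and proves the claim.

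In each cluster $C$ choose an index $c$ minimizing $\sum_{j\in C}\tau(e_j)\varrho(c,j)^2$, and put $c(j)=c$ for $j\in C$. By \eqref{eq:tight},
\begin{equation}\label{eq:median}
\sum_j\tau(e_j)\,\varrho(c(j),j)^2\to0\,.
\end{equation}
By the choice of $o$, the mass of $C^\circ$ is at least that of $\{j\in C\mid\varrho(c(j),j)\le r\}$. Hence the union of the sets $C\setminus C^\circ$ has mass tending to $0$. If $i\in C^\circ$ and $j$ lies in a later cluster, then $\varrho(i,j)>r$ by \eqref{eq:tri}. With Step 1, we conclude that every $x\in A$ has a lift with $x_{ij}=0$ whenever $i$ and $j$ lie in different clusters.

\textit{Step 3. The commutant.} By \eqref{eq:W} and \eqref{eq:median}, the block diagonal contraction $\bigoplus_jW_{c(j),j}$ from $H$ to $\bigoplus_je_{c(j)}H$ is asymptotically a unitary that intertwines $u$ with $\bigoplus_ju_{c(j)}$. It identifies the two ultraproducts. It also preserves (I), because $\sum_l\|b_{jl}z\|_2^2\le\|z\|_2^2$ for any error term $z$ in the $j$-th block. So we may assume that
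\[H=\bigoplus_CH_C\otimes\CC^{|C|}\qquad\text{and}\qquad u=\bigoplus_Cu_C\otimes1\,.\]
Put $A_n=\bigoplus_C1\otimes\mathrm M_{|C|}(\CC)$. Clearly $\prod_\omega A_n\subset A$.

Conversely, let $x\in A$ be a contraction, lifted as in Step 2. Its entries $x_{ij}$, for $i,j\in C$, are operators on $H_C$. Write $x_{ij}=|x_{ij}^*|w_{ij}$ with $w_{ij}$ unitary, and let $\sigma_{ij}$ be the normalized trace of $|x_{ij}^*|$. Then $\sum_j\sigma_{ij}^2\le1$. By (I), $\sum_{i,j}\|x_{ij}-\sigma_{ij}w_{ij}\|_2^2\to0$. So the positive families
\[\tfrac12\sigma_{ij}(1+\operatorname{Re}w_{ij})\qquad\text{and}\qquad\tfrac12\sigma_{ij}(1+\operatorname{Im}w_{ij})\,,\]
placed in the $i$-th block, are central. By (I) again, they are asymptotically scalar. Thus $\|x-E_{A_n}(x)\|_2\to0$.
\end{proof}

\subsection{End of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Put $A=M'\cap\cM$. Fix $\eta$ and take $(e_j)$ and $(a_j)$ from Proposition \ref{prop:blocks}, omitting the $e_j$ that are zero. Let $K$ be the external direct sum $\bigoplus_je_jH$. The ratio $\dim K/\dim H$ lies between two positive constants.

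Since $\sum_je_j$ is bounded, $x\mapsto\bigoplus_je_jxe_j$ defines a normal unital completely positive map from $\cM$ to $\cM_K=\prod_\omega\B(K_n)$. As $(e_j)$ is central, $F$ lies in its multiplicative domain. So we get an embedding $M\subset\cM_K$. In it, $u\in F$ lifts to $\bigoplus_ju_j$, where $u_j$ is a unitary polar part of $e_jue_j$ on $e_jH$. We have
\[\sum_j\bigl(\|ue_j-u_j\|_2^2+\|e_ju-u_j\|_2^2\bigr)\to0\,.\]
Hence a family as in (I) is central for the new lifts if and only if it is central for the old ones. By Proposition \ref{prop:sort}, $M'\cap\cM_K$ is internal.

The contraction $V=(e_ja_j)_j:H\to K$ asymptotically intertwines the two copies of $M$, and $\tau(V^*V)\ge1-3\eta$. Its polar decomposition in the ultraproduct gives a projection $z\in A$ with $\tau(z)\ge1-3\eta$ such that $zAz$ is the transport of a corner of $M'\cap\cM_K$. So $zAz+\CC(1-z)=\prod_\omega A_n^\eta$ is internal. Every bounded sequence $\Psi x$ represents an element of $A$. Therefore
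\[\lim\sup_{b\in(A_n^\eta)_1}\cE(b)=0\,,\qquad\lim\sup_{\|x\|\le1}\|\Psi x-E_{A_n^\eta}(\Psi x)\|_2\le2\sqrt{3\eta}\,.\]
Let $\eta_n\to0$ sufficiently slowly and put $A_n=A_n^{\eta_n}$. The first relation gives $\prod_\omega A_n\subset A$. The second gives the reverse inclusion, since $\Psi x=x$ for $x\in A$.
\end{proof}

\section{Applications}

\subsection{Possible indices}

Theorems \ref{thm:A} and \ref{thm:C} both follow from the next result.

\begin{theorem}\label{thm:index}
Let $N\subset M$ be an extremal inclusion of property (T) II$_1$ factors of index $\lambda<\infty$. Assume that $M_1=\langle M,e\rangle$ is contained in a matrix ultraproduct $\cM$, and that $E_{L'}(e)=\lambda^{-1}$ for some von Neumann subalgebra $L\subset M'\cap\cM$. Then $\lambda\in\EE^2$.
\end{theorem}

\begin{proof}
Put $A=M'\cap\cM$ and $B=M_1'\cap\cM$. On $M_1$, the map $E_A$ agrees with $E_{M'\cap M_1}$. Since $L\subset A$, we have
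\begin{equation}\label{eq:two}
E_A(e)=\lambda^{-1}\qquad\text{and}\qquad E_{A'}(e)=\lambda^{-1}\,.
\end{equation}

\textit{Step 1. We have $exe=E_B(x)e$ for all $x\in A$.}

Take a basis $(m_j)$ of $M$ over $N$, so that $\sum_jm_jem_j^*=1$ \cite{PP86}. Put $y=\sum_jm_jexem_j^*$. As $exe$ commutes with $N$, we get
\[y\,mem'=m\,exe\,m'=mem'\,y\qquad\text{for all }m,m'\in M\,.\]
So $y\in B$ and $ye=exe$. For $z\in B$ we have $\tau(yz)=\tau(xz\,ae)$, where $a=\sum_jE_N(m_j^*m_j)$ has trace $\lambda$. Averaging over $\cU(N)$ gives $E_A(ae)=\lambda E_A(e)=1$. Hence $\tau(yz)=\tau(xz)$, that is, $y=E_B(x)$.

\textit{Step 2. There are inclusions $\tilde B_n\subset\tilde A_n$ of finite dimensional tracial algebras and linear contractions $\Theta_n:\tilde A_n\to\B(H_n)$ that induce a trace preserving isomorphism of $\prod_\omega\tilde B_n\subset\prod_\omega\tilde A_n$ onto $B\subset A$.}

By Theorem \ref{thm:D}, we can write $A=\prod_\omega A_n$ and $B=\prod_\omega B_n$. We use the perturbation argument of \cite{Ch79}. Let $\langle\B(H_n),p\rangle$ be the basic construction of $A_n\subset\B(H_n)$, with the trace that gives $p$ the value $1$. For this trace,
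\[\|upu^*-p\|_2^2=2\bigl(1-\|E_{A_n}(u)\|_2^2\bigr)\to0\qquad\text{uniformly in }u\in\cU(B_n)\,.\]
Average $p$ over $\cU(B_n)$ and let $r$ be the spectral projection of the average for $[1/2,1]$. Then $r$ commutes with $B_n$ and $\|r-p\|_2\to0$. Put $\tilde A_n=r\langle\B(H_n),p\rangle r$ and $\tilde B_n=B_nr$, with the normalized trace. Define $\Theta_n(y)\in A_n$ by $pyp=\Theta_n(y)p$. Since $\|r-p\|_2\to0$, these maps induce a trace preserving isomorphism onto $A$. Also $\|\Theta_n(br)-b\|_2\to0$ uniformly on the unit ball of $B_n$.

\textit{Step 3. The elements $f_n=\int_{\cU(\tilde A_n)}u\,E_{\tilde B_n}(u^*)\,du$ satisfy $\|f_n-\lambda^{-1}\|_2\to0$.}

Let $f\in A$ be represented by $\Theta_n(f_n)$. Lift $e$ to projections $e_n$, and let $e'\in\cM$ be represented by $\int\Theta_n(u)e_n\Theta_n(u)^*\,du$. Invariance of the Haar measure shows that $e'$ commutes with $A$. Also $\tau(e'y)=\tau(ey)$ for all $y\in A'\cap\cM$. So $e'=E_{A'}(e)=\lambda^{-1}$.

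By Step 1, $ueu^*e=uE_B(u^*)e$ for all $u\in\cU(A)$. This holds uniformly over $\cU(\tilde A_n)$, and integration gives $e'e=fe$. Thus $(f-\lambda^{-1})e=0$. Applying $E_A$ and \eqref{eq:two}, we get $f=\lambda^{-1}$.

\textit{Step 4. The graphs.} Write $\tilde B_n=\bigoplus_v\mathrm M_{b_v}(\CC)$ and $\tilde A_n=\bigoplus_w\mathrm M_{a_w}(\CC)$, with minimal central projections $z_v,z_w$ and inclusion matrix $\Gamma=(\Gamma_{vw})$. Let $s_v$ and $t_w$ be the traces of minimal projections. In terms of matrix units, $\int u\otimes u^*\,du=\sum_wa_w^{-1}\sum_{i,j}e^w_{ij}\otimes e^w_{ji}$. This gives
\[f_n=\sum_{v,w}f_{vw}\,z_vz_w\,,\qquad f_{vw}=\frac{b_vt_w}{a_ws_v}\,.\]
The numbers $m_{vw}=\tau(z_vz_w)=\Gamma_{vw}b_vt_w$ form a probability distribution, with marginals $\mu_v=b_vs_v$ and $\mu_w=a_wt_w$. We have
\begin{equation}\label{eq:graph}
\Gamma_{vw}=f_{vw}^{-1/2}\,\frac{m_{vw}}{\sqrt{\mu_v\mu_w}}\,.
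\end{equation}
Fix $0<\beta<1$. Let $\Gamma'$ be obtained from $\Gamma$ by replacing with $0$ the entries where $|f_{vw}^{-1/2}-\sqrt\lambda|>\beta$. By Step 3, the $m$-measure of these entries tends to $0$. The matrix $(m_{vw}/\sqrt{\mu_v\mu_w})$ has norm at most $1$ by the Cauchy--Schwarz inequality. So \eqref{eq:graph} gives $\|\Gamma'\|\le\sqrt\lambda+\beta$. On the other hand,
\[\|\Gamma'\|\ge\sum_{v,w}\Gamma'_{vw}\sqrt{\mu_v\mu_w}\ge(\sqrt\lambda-\beta)(1-o(1))\,.\]
The entries of $\Gamma'$ are non-negative integers and $\beta$ is arbitrary. Hence $\lambda\in\EE^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Embed $M\boxtimes_{e_N}M^\op$ into a matrix ultraproduct and apply Theorem \ref{thm:index} with $L=M^\op$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $P\subset Q$ be the property (T) inclusion and $\lambda=[M:N]$. By non-degeneracy, $[Q:P]=\lambda$ and $Q_1=\langle Q,e_N\rangle\subset M_1^\omega$ is the basic construction. As $Q$ is separable and $M$ is hyperfinite, there are matrix subfactors $K_n\subset M$ with $Q\subset\prod_\omega K_n$. Then $L=\prod_\omega(K_n'\cap M)$ commutes with $Q$.

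Irreducibility gives $(K_n'\cap M)'\cap M_1=K_n$, and $E_{K_n}(e_N)=\lambda^{-1}$. So $E_{L'}(e_N)=\lambda^{-1}$, and the same holds for some separable subalgebra $L_0\subset L$. The algebra generated by $Q_1$ and $L_0$ is a separable subalgebra of $M_1^\omega\cong R^\omega$. It embeds into a matrix ultraproduct, and Theorem \ref{thm:index} applies.
\end{proof}

\subsection{Property (T) subfactors of arbitrary index}

We now prove Theorem \ref{thm:B}. Fix $\lambda>4$ and put $\delta=\sqrt\lambda$. We start from a free model of the Temperley--Lieb--Jones category. We then impose small cancellation relations, so that a Kazhdan group generates a subalgebra on which the category still acts.

\subsubsection{Algebras with a Temperley--Lieb--Jones symmetry}

Let $X$ be the generator of the Temperley--Lieb--Jones C$^*$-category with loop parameter $\delta$. Let $\cup:1\to X\otimes X$ satisfy $\cup^*\cup=\delta$ and $(1\otimes\cup^*)(\cup\otimes1)=1$. Denote by $\cD$ the von Neumann algebra of bounded matrices $(c_{lk})_{l,k\ge0}$ with $c_{lk}\in\operatorname{Hom}(X^{\otimes k},X^{\otimes l})$. It is a product of type I factors, one for each simple object. Let $1_k\in\cD$ be the identity of $X^{\otimes k}$, and $\Tr$ the Markov trace, with $\Tr(1_k)=\delta^k$. Put
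\[\rho(c)=c\otimes1_X\,,\qquad\ell(c)=1_X\otimes c\,,\qquad v=\sum_k1_k\otimes\cup\,.\]

A \emph{TLJ algebra} is a von Neumann algebra $\cA\supset\cD$ with the following data.
\begin{itemize}
\item A faithful normal conditional expectation $E:\cA\to\cD$ such that $\Tr\circ E$ is a trace.
\item An extension of $\rho$ to a normal $*$-endomorphism of $\cA$ such that $E\rho=\rho E$ and $vy=\rho^2(y)v$ for all $y\in\cA$.
\end{itemize}
For a countable group $G$, the algebra $\cD\vnt\rL(G)$ with $\rho\otimes\mathrm{id}$ is an example. A free product of TLJ algebras over $\cD$ is a TLJ algebra, because $\rho$ maps reduced words to reduced words and scales the trace by $\delta$. From now on, $*$ without a subscript denotes the free product over $\cD$.

For a unitary $f\in1_0\cA1_0$, put $\hat f=\sum_k\rho^k(f)$. This unitary commutes with the elements $1_k$ and $\rho^j(v)$, which generate $\cD$. Moreover $\rho(\hat f)=\rho(1)\hat f$.

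We need two facts about free products. A unitary $x$ is called \emph{Haar} if it commutes with $\cD$ and $E(x^k)=0$ for $k\ne0$.
\begin{itemize}
\item[(F1)] Let $x$ be Haar and free from $\cA$, and let $g,h\in\cA\cap\cD'$ be unitaries. Then $gx^{\pm1}h$ is Haar and free from $\cA$.
\item[(F2)] Let $G$ be a free product of groups, among which are copies $G_1,G_2$ of $\FF_2$. Let $y\in\cA*(\cD\vnt\rL(G))$. If $y$ commutes with $G_1$, then $y\in\cD$. If $y$ intertwines $G_1$ with $G_2$ along an isomorphism, then $y=0$.
\end{itemize}
Fact (F1) follows by expanding reduced words. For (F2), the representation of $G\times G$ on $\rL^2$ of the free product is the sum of $\rL^2(\cD)\otimes\ell^2(G)$ and a multiple of the regular representation. The relevant orbits in $G$ are all infinite, except for the conjugacy class of the identity.

\begin{lemma}
There is a TLJ algebra $\cG$ that is a factor.
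\end{lemma}

\begin{proof}
Let $\ell^\dagger$ be the adjoint of $\ell$ for $\Tr$; it closes the leftmost strand. Let $z$ be a $\cD$-valued circular element with $E(zcz^*)=\ell(c)$ and $E(z^*cz)=\ell^\dagger(c)$. Then $\Tr\circ E$ is a trace on $\cG_0=\langle\cD,z\rangle$ \cite{Sh99}. Since $\ell$ is multiplicative, $zc=\ell(c)z$ for $c\in\cD$.

We have $\rho\ell=\ell\rho$ and $\rho(\ell^\dagger(c))=\rho(1)\ell^\dagger(\rho(c))\rho(1)$. Moments of $z$ are sums of nested products of $\ell$ and $\ell^\dagger$. So $\rho(z)=z\rho(1)$ defines an extension of $\rho$ commuting with $E$. The relation $vy=\rho^2(y)v$ for $y=z,z^*$ follows from $zc=\ell(c)z$. Thus $\cG_0$ is a TLJ algebra.

Put $\cG=\cG_0*(\cD\vnt\rL(\FF_2))$. By (F2), a central element $c$ lies in the center of $\cD$. As it commutes with $z$, we have $\ell(c)=c\,\ell(1)$. So $c$ takes the same value on a simple object $Z$ and on the summands of $X\otimes Z$. Hence $c$ is scalar.
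\end{proof}

\subsubsection{The relations}

Choose partial isometries $\xi_1,\dots,\xi_m\in1_1\cG1_0$ with $\sum_i\xi_i\xi_i^*=1_1$. Consider the TLJ algebra $\cG*(\cD\vnt\rL(\FF_2))*(\cD\vnt\rL(\mathbb Z))$. Write $h,h'$ for the generators of the new copy of $\FF_2$, and $x$ for the generator of $\mathbb Z$. Choose finitely many unitaries in the corner by $1_0$ whose span contains
\begin{equation}\label{eq:list}
h1_0\,,\quad h'1_0\,,\quad\xi_i^*\xi_j\,,\quad\xi_j^*\rho(\xi_i)^*v1_0\,,\quad\xi_i^*x\xi_jx^*\qquad(1\le i,j\le m)\,.
\end{equation}
Let $(f_1,s_1),\dots,(f_k,s_k)$ list all pairs made of one of these unitaries and a letter in $\{a,b\}$.

Proposition \ref{prop:pres} gives a graph $\Gamma_0$ labelled by $a,b$, positive words $w_1,\dots,w_k$ and an integer $p$. The group $T=\langle a,b\mid\Gamma_0\rangle$ has property (T). After a cyclic permutation, $w_i$ starts with $s_i$. Let $\cX$ be the Cayley graph of
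\[\Lambda=\langle a,b\mid\Gamma_0,w_1,\dots,w_k\rangle\,.\]
The \emph{cells} are the copies of $\Gamma_0$ and of the cycles $w_i$ in $\cX$. A set of edges of a cell is \emph{small} if it lies in a ball of radius $3p$ of that cell.

Take a copy $G_g$ of $\FF_2$ for each $g\in\Lambda$, and put $\cB=\cG*(\cD\vnt\rL(*_gG_g))$. The group $\Lambda$ acts on $\cB$, fixing $\cG$ and permuting the $G_g$. We want to adjoin a unitary $x_e$ commuting with $\cD$ for every edge $e$ of $\cX$, subject to the following relations. An edge traversed backwards contributes $x_e^*$.
\begin{itemize}
\item[(R1)] The product of the $x_e$ along any closed path in a copy of $\Gamma_0$ is $1$.
\item[(R2)] The product of the $x_e$ along the cycle $w_i$ based at $g$ is $\hat f_i$. Here $f_i$ is formed with $\cG$, $G_g$ and $x=x_{e_0}$, where $e_0$ is the first edge of this cycle.
\end{itemize}

Call a set $Y$ of edges \emph{independent} if the $x_e$, $e\in Y$, are Haar and are free from each other and from $\cB$. They then generate with $\cB$ a canonical TLJ algebra $\cA_Y$.

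We first treat a single cell $\sigma$. If $\sigma$ is a copy of $\Gamma_0$, take the edges of a spanning tree independent, and define the others by (R1). If $\sigma$ is a cycle $w_i$, choose an edge $e_*\ne e_0$, take the other edges independent, and define $x_{e_*}$ by (R2). By (F1), the resulting algebra $\cA_\sigma$, together with its generators $x_e$, does not depend on the spanning tree or on $e_*$. A small set $Y$ is a forest, and in a cycle it omits at least two edges. So $Y$ is independent, and
\begin{equation}\label{eq:cell}
\cA_\sigma=\cA_Y*(\cD\vnt\rL(\text{a free group}))\,.
\end{equation}
All edges satisfy $\rho(x_e)=\rho(1)x_e$.

\begin{proposition}\label{prop:dev}
There is a TLJ algebra $\cN=\cB*(\cD\vnt\rL(\text{a free group}))$, generated by $\cB$ and unitaries $x_e\in\cD'$ that satisfy (R1), (R2) and $\rho(x_e)=\rho(1)x_e$. The action of $\Lambda$ on $\cB$ extends to $\cN$, preserving $E$ and sending $x_e$ to $x_{ge}$.
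\end{proposition}

\begin{proof}
For a finite set $\Sigma$ of cells, let $|\Sigma|$ be its set of edges. Call $\sigma\in\Sigma$ \emph{extreme} if $\sigma\cap|\Sigma\setminus\sigma|$ is small in $\sigma$. By Lemma \ref{lem:far}, any cell of $\Sigma$ at maximal distance from a given vertex is extreme.

By induction on the size of $\Sigma$, starting from $\cA_\emptyset=\cB$, we construct algebras $\cA_\Sigma$ generated by $\cB$ and the $x_e$, $e\in|\Sigma|$, with two properties.
\begin{enumerate}
\item[(i)] If $\sigma\in\Sigma$ is extreme and $Y=\sigma\cap|\Sigma\setminus\sigma|$, then $\cA_\Sigma=\cA_{\Sigma\setminus\sigma}*_{\cA_Y}\cA_\sigma$.
\item[(ii)] If $\sigma_0\notin\Sigma$ is a cell and $Y_0\subset\sigma_0\cap|\Sigma|$ is small in $\sigma_0$, then $Y_0$ is independent in $\cA_\Sigma$.
\end{enumerate}
By (ii) for $\Sigma\setminus\sigma$, the right hand side of (i) makes sense. We check that it does not depend on $\sigma$. Let $\sigma'$ be another extreme cell, with corresponding set $Y'$, and put $\Sigma'=\Sigma\setminus\{\sigma,\sigma'\}$. Let $\cA^0$ be obtained from $\cA_{\Sigma'}$ by freely adjoining Haar unitaries for the edges of $\sigma\cap\sigma'$ outside $|\Sigma'|$. Both $Y$ and $Y'$ are independent in $\cA^0$. By (i) for the smaller set,
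\[\cA_{\Sigma\setminus\sigma}=\cA^0*_{\cA_{Y'}}\cA_{\sigma'}\,.\]
So the right hand side of (i) is the amalgamated free product of $\cA^0$ with $\cA_\sigma$ along $\cA_Y$ and with $\cA_{\sigma'}$ along $\cA_{Y'}$. This is symmetric in $\sigma$ and $\sigma'$.

For (ii), choose $\sigma\in\Sigma$ at maximal distance from a vertex of $\sigma_0$. Then $\sigma$ is extreme in $\Sigma\cup\{\sigma_0\}$. With $Y$ as in (i), the set $Y\cup(Y_0\cap\sigma)$ is therefore small in $\sigma$, hence independent in $\cA_\sigma$. By (i), the edges of $Y_0$ outside $|\Sigma\setminus\sigma|$ are Haar, and free from each other and from $\cA_{\Sigma\setminus\sigma}$. The remaining edges of $Y_0$ are independent by induction. This proves (ii).

By (i) and \eqref{eq:cell}, $\cA_\Sigma$ is obtained from $\cA_{\Sigma\setminus\sigma}$ by freely adjoining Haar unitaries. So it is a TLJ algebra with $\rho(x_e)=\rho(1)x_e$.

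Let $\Sigma(o,r)$ be the finite set of cells within distance $r$ of a vertex $o$. If $\Sigma\supset\Sigma(o,r)$ is finite, removing the cells farthest from $o$ one at a time shows that $\cA_{\Sigma(o,r)}\subset\cA_\Sigma$. Hence the inductive limit $\cN$ of the algebras $\cA_{\Sigma(o,r)}$, as $r\to\infty$, does not depend on $o$. It has the stated form. Every edge lies in a cell, and the construction commutes with translations. So $\Lambda$ acts as required.
\end{proof}

\subsubsection{The subfactor}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The crossed product $\cN\rtimes\Lambda$ is a TLJ algebra, with $\rho(u_g)=\rho(1)u_g$. For $s\in\{a,b\}$, let $x_s$ be the unitary of the edge from $1$ to $s$, and put $t_s=x_su_s$. A word in $t_a,t_b$ that is trivial in $\Lambda$ equals the product of the $x_e$ along the corresponding closed path. By (R1), $t_a$ and $t_b$ define a representation of $T$. Put
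\[M_0=\{t_a1_0,\ t_b1_0\}''\subset1_0(\cN\rtimes\Lambda)1_0\,.\]
By (R2), $M_0$ contains all elements of \eqref{eq:list}, formed with $G_1$ and with $x=x_a$ or $x=x_b$.

Let $y=\sum_gy_gu_g$ commute with $G_1$. Then $y_g$ intertwines $G_1$ with $G_g$. By (F2), $y\in\cD$. Since $M_0$ contains $G_11_0$ and $1_0\cD1_0=\CC1_0$, the algebra $M_0$ is a II$_1$ factor. It has property (T), because $T$ generates it.

As $\xi_i^*\xi_j\in M_0$, the space $M=\sum_{i,j}\xi_iM_0\xi_j^*$ is a II$_1$ factor with unit $1_1$. It is the amplification of $M_0$ by $\delta$. Since $u_s$ commutes with $\cG$, we have
\[\xi_i^*t_s\xi_j=(\xi_i^*x_s\xi_jx_s^*)\,t_s\in M_0\,.\]
Hence $\rho(t_s1_0)=t_s1_1\in M$. So $N=\rho(M_0)$ is a subfactor of $M$, and both have property (T). As $N$ contains $G_11_1$, we have $N'\cap M\subset1_1\cD1_1=\CC1_1$.

It remains to compute the index. Let $\cH$ be the $\rL^2$-closure of $\sum_i\xi_iM_0$. It is an $M_0$-$M_0$-bimodule, with left action through $\rho$ and right dimension $\delta$. The map $\xi\otimes\eta\mapsto\rho(\xi)\eta$ identifies $\cH\otimes_{M_0}\cH$ with the closure of $\sum_{i,j}\rho(\xi_i)\xi_jM_0$, and similarly for three factors. By \eqref{eq:list}, this closure contains the vector $\cup=v1_0$, which is $M_0$-central. Under these identifications, $\xi\otimes\cup$ becomes $(1\otimes\cup)\xi$ and $\cup\otimes\eta$ becomes $(\cup\otimes1)\eta$. Hence
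\[\langle\cup\otimes\eta,\ \xi\otimes\cup\rangle=\langle\eta,\xi\rangle\,.\]
These are the conjugate equations, so $\cH$ is isomorphic to its contragredient. Its left dimension is therefore also $\delta$, and $[M:N]=\delta^2=\lambda$.

The last assertion of the theorem follows from Theorem \ref{thm:A}.
\end{proof}

\section{Appendix}

In this appendix we prove the two facts on small cancellation used above. A graphical presentation consists of finite connected graphs with reduced labellings by $a,b$. Its relators are the labels of closed paths. A \emph{piece} is a reduced word that can be read in two different places of these graphs. We refer to \cite{OW07,Gr15} for background.

\begin{proposition}\label{prop:pres}
For every $k\ge1$ there are a labelled graph $\Gamma_0$, positive words $w_1,\dots,w_k$ containing both letters, and an integer $p$ with the following properties. The group $\langle a,b\mid\Gamma_0\rangle$ has property (T). In the presentation given by $\Gamma_0$ and the cycles $w_i$, all pieces have length at most $p$ and all girths are at least $100p$.
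\end{proposition}

\begin{proof}
We use Gromov's graphs, as constructed in \cite[Section 7]{OW07}. For every $\alpha>0$ there is a graph $\Gamma_0$ of arbitrarily large girth $g$, labelled by two letters, that presents a Kazhdan group and whose pieces are shorter than $\alpha g$. Take $\alpha=10^{-3}$ and $g$ so large that $L=\lfloor g/300\rfloor\ge300(k+1)$. The word $a^L$ cannot be read in $\Gamma_0$, since $a^{L-1}$ would then be a piece. Put
\[w_i=\prod_{j=1}^{300}a^Lb^{300i+j}\,.\]
A piece between these cycles contains no subword $ab^ra$ with $r\ge1$. A piece between a cycle and $\Gamma_0$ does not contain $a^L$. So $p=3L$ works.
\end{proof}

For such a presentation, the cells are embedded in the Cayley graph and are convex \cite[Lemma 2.15]{GS18}. A reduced path in two distinct cells is a piece.

\begin{lemma}\label{lem:far}
Let $o$ be a vertex, $\sigma$ a cell and $x$ a vertex of $\sigma$ closest to $o$. If $\sigma'\ne\sigma$ is a cell with $d(o,\sigma')\le d(o,\sigma)$, then $\sigma\cap\sigma'$ lies in the ball of radius $3p$ around $x$ in $\sigma$.
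\end{lemma}

\begin{proof}
We first claim that if $\gamma_1,\gamma_2$ are geodesics from $o$ that meet a cell $\sigma$ only at their endpoints, then these endpoints are at distance at most $p$ in $\sigma$.

Assume that the endpoints differ. Choose a path $\beta$ in $\sigma$ joining them, and a disc diagram for $\gamma_1\beta\gamma_2^{-1}$ whose faces are closed paths in cells. Make these choices so as to minimize first the number of faces and then the number of edges. All interior arcs and all arcs along $\beta$ are then pieces, since otherwise we could merge two faces or reroute $\beta$. Attach one new face along $\beta$.

Every interior face of the new diagram has at least $100$ arcs. By \cite[Theorem 9.4]{MW02}, the diagram is a ladder, or it has at least three spurs or shells. Here a shell is a face with one exterior arc and at most three interior arcs. The exterior arc of a shell cannot lie in $\gamma_1$ or $\gamma_2$, because it would have length at least $97p$ and could be replaced by a path of length at most $3p$. So apart from the new face there is at most one spur or shell, located at $o$. The diagram is therefore a ladder with the new face at one end. Then $\beta$ is a single piece, which proves the claim.

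Now let $y$ be a vertex of $\sigma\cap\sigma'$ and take a geodesic from $o$ to $y$. Let $z$ and $z'$ be its first vertices in $\sigma$ and $\sigma'$. By convexity it stays in each cell after entering it. So $d(z,y)\le p$ or $d(z',y)\le p$. In the second case, the claim applied to $\sigma'$ gives
\[d(o,\sigma')\ge d(o,z')-p\ge d(o,y)-2p\ge d(o,\sigma)+d(z,y)-2p\,.\]
In both cases $d(z,y)\le2p$. By the claim, $d(x,z)\le p$, and the lemma follows.
\end{proof}

\end{document}
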